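\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\aF}{\mathfrak{F}}
\newcommand{\aG}{\mathfrak{G}}
\newcommand{\aM}{\mathfrak{M}}
\newcommand{\sma}{\wedge}
\newcommand{\BPn}[1]{BP\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Commutativity of $BP$ at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At an odd prime $p$, $BP$ is an $E_{2p-3}$ ring spectrum. It is not an
$E_{2p+2}$ ring spectrum.
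\end{abstract}

\maketitle

\section{Introduction}

The Brown--Peterson spectrum $BP$ carries the same $p$-local
information as the complex cobordism spectrum $MU$, but it has no
geometric model from which to read off a coherently commutative
product. May \cite{May} asked whether it is an $E_{\infty}$ ring
spectrum nonetheless. Basterra and Mandell \cite{BM} proved that it is
an $E_{4}$ ring spectrum. Lawson \cite{Lawson} for $p=2$ and Senger
\cite{Senger} for odd $p$ then answered May's question by proving that
it is not an $E_{2(p^{2}+2)}$ ring spectrum.

Write $\coh(p)$ for the largest $n$ such that $BP$ admits an $E_{n}$
ring structure at the prime $p$. These theorems say that
$4\leq \coh(p)\leq 2p^{2}+3$, and Senger \cite[Question~1.5]{Senger}
asks whether $\coh(p)$ is constant and, if not, how it varies with $p$.
In this paper, we determine $\coh(p)$ up to an additive constant.

\begin{thm}\label{mainthm}
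Let $p$ be an odd prime.
\begin{enumerate}
\item $BP$ admits the structure of an $E_{2p-3}$ ring spectrum.
\item $BP$ does not admit the structure of an $E_{2p+2}$ ring spectrum.
Neither does $\BPn{h}$ for any $h\geq 3$, nor the $p$-completion of any
of these spectra.
\end{enumerate}
\end{thm}

\begin{cor}
For odd $p$, we have $2p-3\leq \coh(p)\leq 2p+1$. In particular, for
fixed $n$, $BP$ is an $E_{n}$ ring spectrum at all but finitely many
primes.
\end{cor}

We do not know which of the five remaining values $\coh(p)$ takes. At
$p=3$ the lower bound of \cite{BM} is better than ours, and we prove
nothing at $p=2$.

The construction in part~(i) does not involve $MU$. We start with the
cochains on products of copies of $\mathbb{C}P^{\infty}$, graded as in
the work of Campbell and Selick \cite{CS}. Letting the number of factors
tend to infinity gives a graded commutative algebra whose homology is
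the even analogue of Carlsson's algebra \cite{Carlsson}. (For a related
use of these modules at $p=2$, see Kuhn \cite{Kuhn}.) This homology is
the tensor product of a homogenized form of $H_{*}BP$ and an unwanted
factor. In a suitable grading, the unwanted factor begins $2p-2$ degrees
below zero. We remove it using Burklund's obstruction theory for
quotients \cite{Burklund}, and the size of the gap is what leaves an
$E_{2p-3}$ structure.

The computational input for part~(ii) is the Dyer--Lashof operation that
Senger, following Lawson, uses to show that there is no $E_{2p+3}$ ring
map $MU\to BP$ \cite[Theorem~1.3]{Senger}. That theorem does not bound
$\coh(p)$, since an $E_{n}$ structure on $BP$ need not come with an
$E_{n}$ orientation. We show that an $E_{2p+2}$ structure does come with
one after chromatic localization. The reason is that the top delooping
of the space of units is forced to be one of the spaces studied by
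Wilson \cite{Wilson}. We then show that Senger's operation obstructs
$E_{2p+2}$ orientations, although such an orientation is one level short
of what is needed to define the operation on its target.

\subsection*{Outline}
Section~\ref{secquot} constructs the graded $E_{2p-3}$ algebra used for
part~(i). Section~\ref{secunits} identifies the delooped space of units
of an $E_{2p+2}$ structure, and Section~\ref{secorient} produces the
orientation and states the obstruction to it. We assemble these results
in Section~\ref{secmain}. The obstruction is proved in
Section~\ref{secobs}.

\subsection*{Conventions}
We work in $\infty$-categories, as in \cite{HA}. The prime $p$ is odd,
$q=2p-2$, and $\nu(j)=1+p+\dotsb+p^{j}$. We write $S$ for the
$p$-complete sphere spectrum and $H$ for $H\bF_{p}$. Homology has
coefficients in $\bF_{p}$ unless otherwise indicated. From
Section~\ref{secunits} on, $n$ denotes $2p+2$, and Thom spectra and free
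algebras are formed in $S$-modules.

\section{An $E_{2p-3}$ Quotient of a Cochain Algebra}\label{secquot}

The cochain algebras that we need have infinitely many cells in negative
dimensions. We keep track of them through their preduals. Let $\aF$ be
the category of bounded below $p$-complete spectra with homology of
finite type, under the completed smash product. For $X$ in
$\aF^{\mathrm{op}}$, let $H_{k}X$ denote $H^{-k}$ of the corresponding
spectrum. Spanier--Whitehead duality identifies the objects of
$\aF^{\mathrm{op}}$ having finite total homology with the finite
$p$-complete spectra, compatibly with smash products and homology.

Let $\aG$ be the stable symmetric monoidal category of $\bN$-graded
objects of $\aF^{\mathrm{op}}$. We call the grading the \emph{weight},
and we say that an element of $H_{k}X_{w}$ has \emph{shifted degree}
$k+2w$. A map from a complex of dimension at most $2w$ to a
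$2w$-connected spectrum is null, and this gives the following lemma.

\begin{lem}\label{lemvanish}
Let $X$ and $Y$ be objects of $\aG$. If $H_{*}X$ lies in shifted degrees
$<0$ and $H_{*}Y$ lies in shifted degrees $\geq 0$, then $[X,Y]=0$.
\end{lem}

For $i\in\bZ$, let $u_{i}$ be a variable of degree $-2$ and weight
$p^{i}$. Let $V$ be the subalgebra of $\bF_{p}[u_{i}\mid i\in \bZ]$
spanned by the monomials of integer weight. Then
\[
V=P\otimes N,\qquad P=\bF_{p}[u_{0},u_{1},\dotsc],
\]
where $N$ is spanned by the monomials of integer weight in
$u_{-1},u_{-2},\dotsc$. A monomial of weight $w$ in $P$ has at most $w$
factors, and one in $N$ has at least $pw$ factors. Thus, $P$ lies in
shifted degrees $\geq 0$, and $N_{w}$ lies in shifted degrees
$\leq -qw$.

\begin{prop}\label{propR}
There is a commutative algebra $R$ in $\aG$ with $R_{0}=S$ and
$H_{*}R=V$. The Steenrod operations on the corresponding spectra are
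given by the multiplicative coaction
$u_{k}\mapsto \sum_{j\geq 0}u_{k-j}^{p^{j}}\otimes \xi_{j}$.
\end{prop}

\begin{proof}
Let $r$ be prime to $p$, let $\mathbb{W}$ be the ring of Witt vectors of
$\bF_{p^{r}}$, and let
$G=\bF_{p^{r}}^{\times}\rtimes \Gal(\bF_{p^{r}}/\bF_{p})$. The order of
$G$ is prime to $p$. This group acts on the space $K(\mathbb{W},2)$, with
$\zeta\in\bF_{p^{r}}^{\times}$ acting through its Teichm\"uller lift
$[\zeta]$. It also acts on the $\bZ/(p^{r}-1)$-graded ring
$\mathbb{W}[t]/(t^{p^{r}-1}-1)$, with the Galois group acting on
coefficients and $\zeta t=[\zeta]t$.

This ring is \'etale over $\bZ_{p}$, and so is the Hopf algebra
$\bZ_{p}[\bZ/(p^{r}-1)]$ whose coaction gives the grading. By
\cite[\S7.5]{HA}, the ring therefore lifts, with its grading and action,
to a commutative $S$-algebra. Reindexing by $\bN$, we get an
$\bN$-graded commutative $S$-algebra with $G$-action whose terms
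$L_{w}$ are finite free $S$-modules. Homotopy orbits are oplax symmetric
monoidal, so the $p$-completions $C^{r}_{w}$ of the spectra
\[
(K(\mathbb{W},2)_{+}\sma DL_{w})_{hG}
\]
form a graded cocommutative coalgebra in $\aF$.

The ring $H^{*}(K(\mathbb{W},2);\bF_{p^{r}})$ is polynomial on the
classes $e_{i}\in \Hom(\mathbb{W},\bF_{p^{r}})$, $i\in\bZ/r$, given by
$e_{i}(a)=\bar a^{p^{i}}$. They are fixed by the Galois group, and
$\zeta e_{i}=\zeta^{-p^{i}}e_{i}$. Hence $H^{*}C^{r}_{w}$ has as an
$\bF_{p}$-basis the monomials $\prod e_{i}^{a_{i}}$ with
$\sum a_{i}p^{i}\equiv w \pmod{p^{r}-1}$. We can write
$e_{i}=\sum b_{s}^{p^{i}}y_{s}$, where the $b_{s}$ are a basis of
$\bF_{p^{r}}$ and the $y_{s}$ are the dual basis of
$H^{2}K(\mathbb{W},2)$. The coaction
$y_{s}\mapsto\sum y_{s}^{p^{j}}\otimes\xi_{j}$ then gives
$e_{k}\mapsto\sum e_{k-j}^{p^{j}}\otimes \xi_{j}$, as in \cite{CS}.

Fix $w$ and $d$. We claim that for large $r$, the map
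$V_{w}\to H^{*}C^{r}_{w}$ sending $u_{i}$ to $e_{i}$ is a bijection on
monomials with $d$ factors. It is injective for large $r$ because such a
monomial in $V_{w}$ involves only indices between $-d$ and $w$. For
surjectivity, fix $l$ with $p^{l}>d+2$, and consider a monomial with $d$
factors in $H^{*}C^{r}_{w}$. If $r$ is large in terms of $w$ and $d$,
there is an $m\geq 0$ with $w\leq p^{m}$ and $m+l\leq r$ such that no
index of the monomial lies strictly between $m$ and $m+l$. Lift the
indices to integers in $[m+l-r,m]$, and let $w'$ be the weight of the
resulting monomial in the $u_{i}$. Then $p^{r-m-l}(w'-w)$ is an integer
divisible by $p^{r}-1$, and its absolute value is at most
$(d+1)p^{r-l}<p^{r}-1$. So $w'=w$, which proves the claim.

Now choose a nonprincipal ultrafilter on the set of $r$. Consider
sequences of connective objects of $\aF$ whose homology in each degree
has dimension bounded independently of $r$. Since $H$ has finite type,
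homology commutes with ultraproducts of such sequences. By the K\"unneth
theorem, the $p$-completed ultraproduct is a symmetric monoidal functor
from such sequences to $\aF$. Applying it to the $C^{r}$ gives a graded
cocommutative coalgebra in $\aF$, which is the required commutative
algebra in $\aG$.
\end{proof}

Because $R_{0}=S$, normalized bar constructions over $R$ are finite in
each weight. The $R$-modules in $\aG$ therefore form a stable symmetric
monoidal category under $\sma_{R}$. The next step is to realize the
quotient $P$ of $V$ as an $R$-module.

\begin{prop}\label{propmodule}
There is a cofiber sequence of $R$-modules $I\to R\to \Gamma$ with the
following properties.
\begin{enumerate}
\item The map $H_{*}R\to H_{*}\Gamma$ is the projection $V\to P$.
\item $I$ has an increasing filtration, finite in each weight, whose
quotients are free modules $R\sma Z_{w}$ for $w\geq 1$. Here $Z_{w}$ is
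concentrated in weight $w$, and its homology lies in shifted degrees
$\leq -q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma^{0}=R$. We construct $\Gamma^{w}$ as the cofiber of a map
$R\sma Z_{w}\to \Gamma^{w-1}$, so that $V\to H_{*}\Gamma^{w}$ is the
projection to $P$ in weights $\leq w$. The sequence stabilizes in each
weight, and $\Gamma$ is its colimit.

Let $X=\Gamma^{w-1}$, and let $X'$ be the quotient module obtained by
replacing the terms of weight $\geq w$ with zero. The fiber of $X\to X'$
begins with $X_{w}$ in weight $w$. Also, $S\sma_{R}X$ is zero in weight
$w$, since $X$ is built from free modules on objects of smaller weight.
It follows that
\[
X_{w}\simeq \Sigma^{-1}(S\sma_{R}X')_{w}.
\]
The bar spectral sequence for $H_{*}(S\sma_{R}X')$ has
\[
E^{2}=\Tor^{V}(\bF_{p},P/P_{\geq w})
=\Tor^{P}(\bF_{p},P/P_{\geq w})\otimes \Tor^{N}(\bF_{p},\bF_{p}).
\]
In weight $w$, this is the sum of a copy of $P_{w}$ in filtration $1$
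and the groups $\Tor^{N}_{s}(\bF_{p},\bF_{p})_{w}$ for $1\leq s\leq w$.
The first summand contributes to $H_{*}X_{w}$ in shifted degrees
$\geq 0$. The others contribute in shifted degrees at most
$-qw+s-1\leq -q$. No differential can cross this gap, so $H_{*}X_{w}$ is
the sum of $P_{w}$ and a group in shifted degrees $\leq -q$.

The same spectral sequence for $R$ in place of $X$ consists in weight
$w$ of a copy of $V_{w}$ in filtration $1$. By naturality, the composite
$V_{w}\to H_{*}X_{w}\to P_{w}$ is the projection. Collapsing the
$2w$-skeleton of a minimal cell structure on the spectrum corresponding
to $X_{w}$ gives a map $Z_{w}\to X_{w}$ in $\aF^{\mathrm{op}}$ that
realizes the part of the homology in negative shifted degrees. This
completes the induction.
\end{proof}

\begin{thm}\label{thmquot}
$\Gamma$ admits the structure of an $E_{2p-3}$ $R$-algebra with unit the
map $R\to\Gamma$.
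\end{thm}

\begin{proof}
We use the following result of Burklund
\cite[Proposition~2.4, Corollary~2.7]{Burklund}. Let $I\to \mathbf{1}$
be a map to the unit of a stable symmetric monoidal category, with
cofiber $\Gamma$. Then there are inductively defined obstructions in the
groups
\[
[\Sigma^{-2-m-c}(\Sigma^{m+1}I)^{\sma k},\Gamma],\qquad
k\geq 2,\quad 0\leq c\leq (m-1)(k-1),
\]
whose vanishing gives an $E_{m}$ algebra structure on $\Gamma$. (The
presentability hypothesis there is met by passing to ind-objects; see
\cite[Remark~1.6]{Burklund}.)

We apply this to $R$-modules with $m=q-1=2p-3$. By
Proposition~\ref{propmodule}, each source above has a filtration, finite
in each weight, with quotients $R\sma Z$, where $H_{*}Z$ lies in shifted
degrees at most $-2-m$. By Lemma~\ref{lemvanish}, all maps from $Z$ and
from $\Sigma Z$ to $\Gamma$ are null. The Milnor sequence now shows that
the obstruction groups are zero.
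\end{proof}

\section{Spaces of Units and Wilson Spaces}\label{secunits}

We turn to part~(ii) of the main theorem. Recall that $n=2p+2$. Fix
$3\leq h\leq\infty$, where $\BPn{\infty}=BP$. In this section and the
next, we suppose given an $E_{n}$ ring spectrum $A$ whose underlying
spectrum is the $p$-completion of $\BPn{h}$.

Since $A$ has even homotopy groups, it receives a map of ring spectra
from $BP$. On Adams $E_{2}$ pages, any such map is the projection from
$\bF_{p}[v_{0},v_{1},\dotsc]$ that kills the $v_{j}$ with $j>h$. Thus,
$\pi_{*}A$ is polynomial over $\bZ_{p}$ on the $v_{j}$ with
$1\leq j\leq h$.

The components of $GL_{1}A$ indexed by $1+p\bZ_{p}$ form a grouplike
$E_{n}$ space. Let $F$ be its $n$-fold delooping. Its homotopy groups
are $\pi_{n}F=1+p\bZ_{p}$ and $\pi_{n+i}F=\pi_{i}A$ for $i>0$. The
purpose of this section is to show that the homotopy type of $F$ does
not depend on the multiplication.

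\begin{thm}\label{thmunits}
There is an equivalence of based spaces
$F\simeq\Omega^{\infty}\Sigma^{n}A$.
\end{thm}

We need two results of Wilson \cite{Wilson}. For even $k$ with
$0<k\leq 2\nu(j)$, the $\bZ_{(p)}$-homology of
$\Omega^{\infty}\Sigma^{k}\BPn{j}$ is free of finite type and
concentrated in even degrees. For such $k$ and for $h\geq j$, there is
an equivalence of spaces
\[
\Omega^{\infty}\Sigma^{k}\BPn{h}\simeq
\Omega^{\infty}\Sigma^{k}\BPn{j}\times
\prod_{j<l\leq h}\Omega^{\infty}\Sigma^{k+|v_{l}|}\BPn{l}.
\]
We apply these with $j=1$ and $k=n=2\nu(1)$. Let
\[
Y_{1}=\Omega^{\infty}\Sigma^{n}\BPn{1},\qquad
Y_{l}=\Omega^{\infty}\Sigma^{n+|v_{l}|}\BPn{l}\quad (l\geq 2).
\]
Each $Y_{l}$ has free homology in even degrees, and the product $Y$ of
the $Y_{l}$ for $l\leq h$ is equivalent to
$\Omega^{\infty}\Sigma^{n}\BPn{h}$. The following lemma also goes back
to \cite{Wilson}.

\begin{lem}\label{lemhur}
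For $k>2\nu(i-1)$, the element $v_{i}$ of
$\pi_{*}\Omega^{\infty}\Sigma^{k}BP$ has zero mod $p$ Hurewicz image.
\end{lem}

\begin{proof}
Using the homology suspension, we can assume that $k=2\nu(i-1)+1$. In
this range of degrees we can replace $BP$ with $\BPn{i}$. In the
fibration
\[
\Omega^{\infty}\Sigma^{k+|v_{i}|}\BPn{i}\to
\Omega^{\infty}\Sigma^{k}\BPn{i}\to
\Omega^{\infty}\Sigma^{k}\BPn{i-1},
\]
the bottom cohomology class of the fiber transgresses to a unit multiple
of $Q_{i}\iota$. It suffices to see that this class is nonzero. The
composite of the Bocksteins for $p,v_{1},\dotsc,v_{i-1}$ maps
$K(\bZ/p,i+1)$ to the base. Up to a unit, it pulls $Q_{i}\iota$ back to
$Q_{i}\dotsb Q_{0}\iota_{i+1}$, which is nonzero on $(B\bZ/p)^{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmunits}]
Map the bottom sphere of $Y_{1}$ to $F$ by $1+p$, and map the bottom
sphere of $Y_{l}$ to $F$ by $v_{l}$ for $l\geq 2$. The homology of $Y$
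relative to the wedge of these spheres is free and even, and $\pi_{*}F$
is even, so there is an extension $\phi\colon Y^{\wedge}_{p}\to F$. In
each degree, the homotopy groups of the source and target are free
$\bZ_{p}$-modules of the same finite rank. It therefore suffices to show
that $\phi$ is surjective on homotopy groups. This is clear in degree
$n$.

For degree $n+q$, let $F_{S}$ be the analogue of $F$ for $S$. Then
$\phi$ restricts to a map of pairs $(Y_{1},S^{n})\to (F,F_{S})$. After
$p$-completion, the relative homotopy group in degree $n+q$ is $\bZ_{p}$
for both pairs. In both cases the boundary map is a surjection onto the
group $\bZ/p$ generated by $\alpha_{1}$, with kernel the absolute
homotopy group. The map between these two copies of $\bZ/p$ is nonzero.
Indeed, Rezk's logarithm $gl_{1}S\to L_{K(1)}S$ is a map of spectra that
takes $1+p$ to the unit $\frac1p\log (1+p)^{p-1}$ \cite{Rezk}, so
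$\alpha_{1}$ acts nontrivially on $1+p\in\pi_{0}gl_{1}S$. It follows
that $\phi$ is an isomorphism in degree $n+q$.

Now let $d>n+q$, and assume that $\phi$ is an isomorphism in lower
degrees. By the relative Hurewicz theorem, the mod $p$ reduction of the
cokernel of $\pi_{d}\phi$ is $H_{d}(F,Y)$. The group $\pi_{d}F$ is
spanned by monomials in the $v_{l}$, and the indecomposable ones are in
the image of $\phi$. So it suffices to show that a decomposable monomial
has zero Hurewicz image in $H_{d}F$.

Write such a monomial as $v_{i}z$, with $i$ the least index that occurs.
It is the image of $v_{i}$ under the map
$\Omega^{\infty}\Sigma^{|z|}BP\to\Omega^{\infty}A$ given by $z$. Because
$p$ is odd,
\[
|z|\geq |v_{i}|=2(p-1)\nu(i-1)>2\nu(i-1).
\]
By Lemma~\ref{lemhur}, $v_{i}z$ has zero Hurewicz image in the zero
component of $\Omega^{\infty}A$. This component is equivalent by
translation to the identity component of $\Omega^{n}F$, and suspending
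$n$ times completes the proof.
\end{proof}

\section{Orientations of $E_{2p+2}$ Ring Spectra}\label{secorient}

Let $W=\Omega^{\infty}\Sigma^{q}\BPn{1}$ be the Adams factor of
$BU_{(p)}$. The components of $\Omega^{\infty}\BPn{1}$ indexed by
$\bZ\subset\bZ_{(p)}$ form an infinite loop space $\bZ\times W$. The
complex $J$-homomorphism gives an infinite loop map from it to
$\Pic(S)$. Let $MP$ be the Thom spectrum of this map, and let $M$ be the
Thom spectrum of its restriction to $W$. Then $MP$ is a $\bZ$-graded
commutative $S$-algebra. Its weight zero part is $M$, and it has a unit
$u\in\pi_{2}MP$ of weight $1$.

The homology of $W$ is polynomial on one generator in each degree $jq$,
and these generators are indecomposable in the homology of $BU$.
Milnor's computation of $\pi_{*}MU$ therefore applies to $M$. It gives
\[
\pi_{*}M=\bZ_{p}[x_{1},x_{2},\dotsc],\qquad |x_{j}|=jq,
\]
where the $x_{j}$ map to part of a set of polynomial generators of
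$\pi_{*}MU^{\wedge}_{p}$. We fix a map of ring spectra $BP\to M$, and we
can then use $v_{k}$ as the generator $x_{\nu(k-1)}$.

Let $L$ denote localization with respect to $K(1)\vee K(2)\vee K(3)$,
which is the $p$-completion of $L_{3}$. By the localization and smash
product theorems \cite[\S7.5]{Ravenel}, the fiber $C_{0}$ of
$A\to L_{3}A$ has homotopy groups
\[
\pi_{*}C_{0}=\Sigma^{-4}\pi_{*}A/
(p^{\infty},v_{1}^{\infty},v_{2}^{\infty},v_{3}^{\infty}).
\]
These are divisible torsion groups in degrees congruent to $-4$ mod $q$.
The fiber $C$ of $A\to LA$ is the $p$-completion of $C_{0}$, so its
homotopy lies in degrees congruent to $-3$ mod $q$. Hence $\pi_{*}LA$ is
even, and $\pi_{*}A\to\pi_{*}LA$ is an isomorphism in degrees divisible
by $q$.

\begin{thm}\label{thmorient}
There is a map of $E_{n}$ ring spectra $M\to LA$.
\end{thm}

\begin{proof}
As in \cite{CM} and \cite{AB}, we treat orientations as sections of a
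fibration. Let $O$ be the space of pairs consisting of a point of $W$
and a map from the associated sphere to $A$ whose homotopy class lies in
$1+p\bZ_{p}$. This is a grouplike $E_{n}$ space over $W$, and its Thom
spectrum has an $E_{n}$ ring map to $A$ \cite[Theorem~3.5]{AB}.
Delooping $n$ times gives a fibration
\[
F\to E\to B^{n}W.
\]
By Theorem~\ref{thmunits}, there is a class $\iota\in A^{n}(F)$ given by
an equivalence $F\to\Omega^{\infty}\Sigma^{n}A$.

We first show that the image of $\iota$ in $(LA)^{n}(F)$ extends over
$E$. The space $B^{n}W$ is the $n$-connected cover of $Y_{1}$. Let
$E'$ be the fiber of $E\to Y_{1}$. The map $F\to E'$ has fiber
$K(\bZ_{(p)},n-2)$. Since $n-2\geq 6$, this space is $K(i)$-acyclic for
$1\leq i\leq 3$ \cite{RW}. Therefore
\[
(LA)^{*}(E')\cong (LA)^{*}(F)\cong (LA)^{*}(Y),
\]
and these groups are concentrated in even degrees. The obstructions to
extending a class in $(LA)^{n}(E')$ over $E$ lie in the groups
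$H^{s+1}(Y_{1};(LA)^{n-s}(E'))$. They are all zero because $Y_{1}$ has
free homology in even degrees.

Let $D$ be the cofiber of $\tau_{\geq 2}C\to A$. The fiber of $D\to LA$
is $\tau_{\leq 1}C$. The pair $(E,F)$ is $(n+q-1)$-connected and
$q\geq 4$, so $[E/F,\Sigma^{n+1}\tau_{\leq 1}C]=0$. It follows that the
image of $\iota$ in $D^{n}(F)$ also extends over $E$. Let $E''$ be the
fiber of an extension $E\to\Omega^{\infty}\Sigma^{n}D$. The fiber of
$E''\to B^{n}W$ is then the fiber of $F\to\Omega^{\infty}\Sigma^{n}D$,
which is $\Omega^{\infty}\Sigma^{n}\tau_{\geq 2}C$.

Let $M''$ be the Thom spectrum of $\Omega^{n}E''\to W$. We have maps of
$E_{n}$ ring spectra
\[
M\longleftarrow M''\longrightarrow A.
\]
The fiber of $\Omega^{n}E''\to W$ is $\Omega^{\infty}\tau_{\geq 2}C$,
which is the $p$-completion of $\Omega^{\infty}\tau_{\geq 4}C_{0}$. The
latter space is $3$-connected, and its $v_{i}$-periodic homotopy groups
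vanish for $0\leq i\leq 3$. By a theorem of Bousfield, in the form given
in \cite[\S2.2]{LMMT}, such a space is $K(i)$-acyclic for $i\leq 3$.
Thus, $LM''\to LM$ is an equivalence, and the required map is
$M\to LM\simeq LM''\to LA$.
\end{proof}

We now state the obstruction. Given polynomial generators $x_{j}$ of
$\pi_{*}M$ with $x_{\nu(2)}=v_{3}$, define $M$-modules
\[
k=M/(p,\ x_{j}\mid j\neq\nu(2)),\qquad K=v_{3}^{-1}k.
\]
The spectrum $K$ is a form of $K(3)$ and has the same acyclics. The bar
construction then shows that $K\sma_{M}(-)$ takes $K(3)$-equivalences of
$M$-modules to equivalences. We prove the following theorem in
Section~\ref{secobs}.

\begin{thm}\label{thmobs}
Let $f\colon M\to A'$ be any map of $E_{n}$ $S$-algebras. If
$f(x_{p})=0$, then the class $1\in\pi_{0}(K\sma_{M}A')$ is zero.
\end{thm}

\section{Proof of the Main Theorem}\label{secmain}

We begin with part~(i). Each $P_{w}$ is finite dimensional, so the
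algebra $\Gamma$ of Theorem~\ref{thmquot} is a graded $E_{2p-3}$ ring
spectrum whose terms are finite $p$-complete spectra. We first give it a
$p$-local form.

The functor on $\aF^{\mathrm{op}}$ given by rationalized
$\bZ_{p}$-cochains is lax symmetric monoidal. Under duality, it agrees
on finite spectra with rationalization. It takes $R\to\Gamma$ to a map
of graded $E_{2p-3}$ ring spectra $R_{\bQ}\to\Gamma_{\bQ}$ whose source
is commutative. Since $V$ is even, the classes $u_{0},u_{1},\dotsc$ lift
to classes with $\bZ_{p}$ coefficients. These lifts define a map to
$R_{\bQ}$ from the free graded commutative $H\bQ$-algebra
$\bQ[u_{0},u_{1},\dotsc]$. Let $\Gamma'$ be the pullback of the
$E_{2p-3}$ ring maps
\[
\bQ[u_{0},u_{1},\dotsc]\longrightarrow\Gamma_{\bQ}\longleftarrow\Gamma.
\]
On integral homology, these are the inclusions of $\bQ[u_{i}]$ and
$\bZ_{p}[u_{i}]$ in $\bQ_{p}[u_{i}]$. So the terms of $\Gamma'$ are
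bounded below $p$-local spectra, and
\[
H_{*}(\Gamma';\bZ)=\bZ_{(p)}[u_{0},u_{1},\dotsc].
\]

In particular, $\Gamma'_{1}$ is a $p$-local $(-2)$-sphere, and $u_{0}$
is a homotopy class. Inverting it gives a $\bZ$-graded $E_{2p-3}$ ring
spectrum (see \cite[Appendix~A]{MNN}). The weight zero part is an
$E_{2p-3}$ ring spectrum with underlying spectrum
$\operatorname{colim}_{w}\Sigma^{2w}\Gamma'_{w}$. It is connective, and
its integral homology is
\[
\bZ_{(p)}[t_{1},t_{2},\dotsc],\qquad t_{k}=u_{k}/u_{0}^{p^{k}}.
\]
The coaction formula of Proposition~\ref{propR} becomes
$t_{k}\mapsto\sum_{j=0}^{k}t_{k-j}^{p^{j}}\otimes\xi_{j}$, where
$t_{0}=1$. Up to conjugation, the map to $H_{*}H$ induced by the bottom
cohomology class therefore takes $t_{k}$ to $\xi_{k}$. Hence this
spectrum has the cohomology of $BP$ as a module over the Steenrod
algebra. By the Adams spectral sequence its homotopy is even, so its
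unit extends to a map from $BP$. This map is an isomorphism on mod $p$
cohomology between $p$-local spectra of finite type, and so is an
equivalence. This proves part~(i).

For part~(ii), note that $p$-completion preserves $E_{n}$ ring
structures. It therefore suffices to show that the $E_{n}$ ring spectrum
$A$ of Section~\ref{secunits} cannot exist. Let $f\colon M\to LA$ be the
map of Theorem~\ref{thmorient}. Since $\pi_{*}M$ lies in degrees
divisible by $q$, its image is contained in the subring $\pi_{*}A$ of
$\pi_{*}LA$. The same holds for the coefficients of the strict
isomorphism between the two $p$-typical formal group laws over
$\pi_{*}LA$ that come from $M$ and from $A$. Thus,
\[
f(v_{k})\equiv v_{k}\pmod{(p,v_{1},\dotsc,v_{k-1})}
\]
in $\pi_{*}A$, and the $f(v_{k})$ for $k\leq h$ are polynomial
generators of $\pi_{*}A$. We use these $v_{k}$ as generators of
$\pi_{*}M$. Subtracting polynomials in them from the other generators,
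we can arrange that $f$ takes all the other generators to zero. In
particular, $f(x_{p})=0$.

The homotopy of $C/p\simeq C_{0}/p$ is $f(v_{3})$-power torsion. It
follows that
\[
\pi_{*}\bigl(v_{3}^{-1}M/(p,v_{1},v_{2})\sma_{M}LA\bigr)
\cong v_{3}^{-1}\pi_{*}A/(p,v_{1},v_{2}).
\]
The $v_{k}$ with $4\leq k\leq h$ form a regular sequence on this module,
and the quotient by them is $\bF_{p}[v_{3}^{\pm1}]$. Each remaining
generator acts on $LA$ by a null map of $M$-modules, so taking its
cofiber is injective on homotopy groups. Hence $1$ is nonzero in
$\pi_{0}(K\sma_{M}LA)$. This contradicts Theorem~\ref{thmobs} and
completes the proof of Theorem~\ref{mainthm}.

\section{Proof of Theorem~\ref{thmobs}}\label{secobs}

Write $x=x_{p}$ and $d=pq$. There are two ways to kill $x$. Let $T$ be
obtained from $M$ by attaching a cell along $x$ in $E_{n}$ $S$-algebras,
and let $T^{c}$ be obtained by attaching the cell in $E_{n}$
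$M$-algebras. The map $f$ of the theorem factors through $T$, whereas
Senger's operation is available for $T^{c}$. We compare the two after
making them periodic. Let $TP$ be obtained from $MP$ by attaching a cell
along $x$ in graded $E_{n}$ $S$-algebras, and let
$TP^{c}=MP\sma_{M}T^{c}$. There is a canonical map $TP\to TP^{c}$ under
$MP$, and in weight zero it is a map $TP_{0}\to T^{c}$.

\begin{lem}\label{lemperiodic}
The map $MP\sma_{M}T\to TP$ is a $K(3)$-equivalence, and the cofiber of
$M\to TP_{0}$ is $d$-connected.
\end{lem}

\begin{proof}
Filter $T$ and $TP$ by giving the attached cell filtration $1$. The
associated graded objects are the coproducts of $M$ and of $MP$ with the
free $E_{n}$ algebra on $S^{d+1}$, and it suffices to prove the
statements for these. The Thom spectrum functor preserves coproducts of
$E_{n}$ algebras \cite{AB}. So these coproducts are the Thom spectra of
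$\Omega^{n}(X\vee S^{n+d+1})$ for $X=B^{n}W$ and for
$X=B^{n}(\bZ\times W)$.

The fiber of the retraction $X\vee S^{n+d+1}\to X$ is
$(\Omega X)_{+}\sma S^{n+d+1}$. Loop multiplication therefore gives an
equivalence
\[
\Omega^{n}X\times\Omega^{n}\Sigma^{n}((\Omega X)_{+}\sma S^{d+1})
\simeq\Omega^{n}(X\vee S^{n+d+1})
\]
of $\Omega^{n}X$-spaces over $\Pic(S)$, naturally in $X$. As modules,
the two Thom spectra are thus the smash products of $M$ and of $MP$ with
the free $E_{n}$ algebra on $(\Omega X)_{+}\sma S^{d+1}$. This proves
the second statement. For the first, the map
$B^{n-1}W\to B^{n-1}(\bZ\times W)$ has $K(3)$-acyclic fiber
$K(\bZ,n-2)$, and the free $E_{n}$ algebra functor preserves
$K(3)$-equivalences.
\end{proof}

The advantage of $MP$ over $M$ is that in its homology, $x$ can be
expressed using power operations on $u$. To exploit this, for a
commutative $H$-algebra $B$ let $U(B)=B\otimes S^{n-1}$ be the tensor in
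commutative $H$-algebras. It comes with an augmentation
$\epsilon\colon U(B)\to B$ and a section $s$ given by the base point.
The canonical map $B\sma S^{n-1}_{+}\to U(B)$ defines a homomorphism
\[
\sigma\colon\pi_{*}B\to\pi_{*+n-1}U(B).
\]
Its adjoint $B\to U(B)^{S^{n-1}}$ is a map of commutative algebras.
Hence $\sigma$ is a derivation, and it commutes with Dyer--Lashof
operations up to sign.

\begin{lem}\label{lemsigma}
For $B=H\sma MP$, the map $\sigma$ is zero on $H_{d}M$.
\end{lem}

\begin{proof}
Let $c_{j}=u^{-p}Q^{j+1}u\in H_{jq}M$. The Thom diagonal gives a map of
commutative $H$-algebras
\[
H\sma MP\to (H\sma_{M}MP)\sma(\bZ\times W)_{+}
\]
that takes $u$ to $u[1]$ and is the Thom isomorphism in weight zero. By
the Cartan formula, it takes $c_{j}$ to $Q^{j}[1]*[-p]\in H_{jq}W$. Up
to a unit, the image of this class in $H_{jq}BU$ is the image of a
generator of $H_{jq}B\bZ/p$ under the regular representation. The Newton
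class $s_{j(p-1)}$ of that representation is
$\sum_{a\in\bF_{p}}(ay)^{j(p-1)}=-y^{j(p-1)}$, where $y$ generates
$H^{2}B\bZ/p$. So $c_{j}$ is indecomposable, and every element of
$H_{d}M$ is a polynomial in $c_{1},\dotsc,c_{p}$.

Since $\sigma$ is a derivation, it kills $u^{-p}$, and
$\sigma c_{j}=\pm u^{-p}Q^{j+1}\sigma u$. For $j\leq p$ this is zero by
instability, because $\sigma u$ has degree $2p+3>2(j+1)$.
\end{proof}

\begin{lem}\label{lemsection}
The map $H\sma_{M}TP_{0}\to H\sma_{M}T^{c}$ is surjective on homotopy
groups.
\end{lem}

\begin{proof}
We use the following facts about operadic modules; see
\cite[\S\S3.4, 7.3.5]{HA} and \cite{Francis}. For a commutative
$H$-algebra $B$, the category $\aM_{B}$ of $E_{n}$ $B$-modules in
$H$-modules is the category of $U(B)$-modules, naturally in $B$. It is
$E_{n}$ monoidal with unit $B$, and its $E_{n}$ algebras are the $E_{n}$
$H$-algebras under $B$. Restriction along $\epsilon$ is a colimit
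preserving $E_{n}$ monoidal functor $\epsilon^{*}$ from $B$-modules to
$\aM_{B}$. On algebras, it is the forgetful functor from $E_{n}$
$B$-algebras to $E_{n}$ $H$-algebras under $B$.

Let $M'$ be the free commutative $S$-algebra on a class $x$ of degree
$d$, mapped to $M$ in the evident way. Let $T'$ be obtained from $M'$ by
attaching a cell along $x$ in $E_{n}$ $M'$-algebras, so that
$T^{c}=M\sma_{M'}T'$. Let $B'=H\sma M'$ and $B=H\sma MP$, with induced
map $\psi\colon B'\to B$.

Both $U(\psi)$ and $s\psi\epsilon$ are maps of commutative algebras
$U(B')\to U(B)$ over $B$. Since $U(B')$ is free on
$S^{d}\sma S^{n-1}_{+}$, their difference is measured by elements in
degrees $d$ and $d+n-1$ of the homotopy of the fiber of
$U(B)\to B$. These elements are $0$ and $\sigma x$. By
Lemma~\ref{lemsigma}, the two maps are homotopic over $B$. Consequently,
the restriction functor $\aM_{B}\to\aM_{B'}$ is naturally equivalent to
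$\epsilon^{*}$ applied to the underlying $B'$-module. Because the
homotopy is over $B$, this equivalence is the canonical one on objects
and maps that come from $B$-modules.

Apply this to the maps
\[
B\to H\sma TP\to H\sma TP^{c}
\]
in $\aM_{B}$, whose composite comes from a map of $B$-modules. The
null-homotopy of $x$ in $TP$ gives a map of $B'$-modules
$B'/x\to H\sma TP$. By the previous paragraph, we get a map
$\epsilon^{*}(B'/x)\to H\sma TP$ in $\aM_{B'}$ under the unit, whose
composite to $H\sma TP^{c}$ is the canonical map.

Now $H\sma T'$ is the free $E_{n}$ $B'$-algebra on the pointed module
$B'\to B'/x$, and $\epsilon^{*}$ preserves such free algebras. We
therefore obtain a map $H\sma T'\to H\sma TP$ of $E_{n}$ algebras under
$B'$ that lifts the canonical map to $H\sma TP^{c}$. Applying
$H\sma_{B'}(-)$ to it gives the first of the maps
\[
H\sma_{M}T^{c}\simeq H\sma_{M'}T'\to H\sma_{M'}TP\to H\sma_{M}TP
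\to H\sma_{M}TP^{c}.
\]
The composite is the inclusion of the weight zero summand. Projecting to
weight zero proves the lemma.
\end{proof}

We can now prove the theorem. For $z$ in the kernel of
$\pi_{*}M\to\bF_{p}$, let $[z]\in\pi_{|z|+1}(H\sma_{M}H)$ be the image
of the top class of $H\sma_{M}M/z$. The ring $\pi_{*}(H\sma_{M}H)$ is
exterior on $[p]$ and the $[x_{j}]$, and it injects into
$\pi_{*}(H\sma_{MU}H)$. In the latter ring, Senger
\cite[Theorem~3.3]{Senger} proves that
\[
Q^{p^{2}+1}[\mathbb{C}P^{p(p-1)}]=-[v_{3}].
\]
The cobordism class of $\mathbb{C}P^{p(p-1)}$ is a $p$-local polynomial
generator, and $[-]$ kills decomposables. So $Q^{p^{2}+1}[x]$ is a unit
multiple of $[v_{3}]$ in $\pi_{*}(H\sma_{M}H)$.

The map $M\to H$ extends to a map of $E_{n}$ $M$-algebras $T^{c}\to H$.
This induces a map of $E_{n}$ $H$-algebras
$H\sma_{M}T^{c}\to H\sma_{M}H$ whose image on homotopy contains $[x]$.
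Since
\[
2(p^{2}+1)-(d+1)=n-1,
\]
the operation $Q^{p^{2}+1}$ in this degree is the top operation
$\xi_{n-1}$ of an $E_{n}$ algebra \cite[III.3.3]{BMMS}. Hence the image
also contains $[v_{3}]$. By Lemma~\ref{lemsection}, $[v_{3}]$ lifts to
$\pi_{*}(H\sma_{M}TP_{0})$.

The cofiber sequence $\Sigma^{|v_{3}|}k\to k\to H$ gives an exact
sequence
\[
\pi_{|v_{3}|+1}(H\sma_{M}X)\xrightarrow{\ \partial\ }\pi_{0}(k\sma_{M}X)
\xrightarrow{\ v_{3}\ }\pi_{|v_{3}|}(k\sma_{M}X),
\]
natural in the $M$-module $X$. Comparing with $X=M/v_{3}$ shows that
$\partial[v_{3}]$ is nonzero for $X=H$. By the second statement of
Lemma~\ref{lemperiodic}, $\pi_{0}(k\sma_{M}TP_{0})$ is $\bF_{p}$,
generated by $1$. It follows that $\partial$ is surjective for
$X=TP_{0}$, so $v_{3}\cdot 1=0$ in $\pi_{*}(k\sma_{M}TP_{0})$.

Thus, $1=0$ in $\pi_{0}(K\sma_{M}TP)$. By the first statement of
Lemma~\ref{lemperiodic}, $K\sma_{M}T$ is a summand of $K\sma_{M}TP$, so
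$1=0$ in $\pi_{0}(K\sma_{M}T)$. Since $f$ factors through $T$, this
proves Theorem~\ref{thmobs}.

\begin{thebibliography}{99}

\bibitem{AB}
O.~Antol\'in-Camarena and T.~Barthel,
\emph{A simple universal property of Thom ring spectra},
J. Topol. \textbf{12} (2019), 56--78.

\bibitem{BM}
M.~Basterra and M.~A. Mandell,
\emph{The multiplication on $BP$},
J. Topol. \textbf{6} (2013), 285--310.

\bibitem{BMMS}
R.~R. Bruner, J.~P. May, J.~E. McClure, and M.~Steinberger,
\emph{$H_{\infty}$ ring spectra and their applications},
Lecture Notes in Math., vol. 1176, Springer, 1986.

\bibitem{Burklund}
R.~Burklund,
\emph{Multiplicative structures on Moore spectra},
arXiv:2203.14787.

\bibitem{CS}
H.~E.~A. Campbell and P.~S. Selick,
\emph{Polynomial algebras over the Steenrod algebra},
Comment. Math. Helv. \textbf{65} (1990), 171--180.

\bibitem{Carlsson}
G.~Carlsson,
\emph{G. B. Segal's Burnside ring conjecture for $(\bZ/2)^{k}$},
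Topology \textbf{22} (1983), 83--103.

\bibitem{CM}
S.~G. Chadwick and M.~A. Mandell,
\emph{$E_{n}$ genera},
Geom. Topol. \textbf{19} (2015), 3193--3232.

\bibitem{Francis}
J.~Francis,
\emph{The tangent complex and Hochschild cohomology of $E_{n}$-rings},
Compos. Math. \textbf{149} (2013), 430--480.

\bibitem{Kuhn}
N.~J. Kuhn,
\emph{New relationships among loopspaces, symmetric products, and
Eilenberg MacLane spaces},
Cohomological methods in homotopy theory, Progr. Math., vol. 196,
Birkh\"auser, 2001, pp.~185--216.

\bibitem{LMMT}
M.~Land, A.~Mathew, L.~Meier, and G.~Tamme,
\emph{Purity in chromatically localized algebraic $K$-theory},
J. Amer. Math. Soc. \textbf{37} (2024), 1011--1040.

\bibitem{Lawson}
T.~Lawson,
\emph{Secondary power operations and the Brown--Peterson spectrum at the
prime $2$},
Ann. of Math. (2) \textbf{188} (2018), 513--576.

\bibitem{HA}
J.~Lurie, \emph{Higher algebra}, 2017.

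\bibitem{MNN}
A.~Mathew, N.~Naumann, and J.~Noel,
\emph{On a nilpotence conjecture of J. P. May},
J. Topol. \textbf{8} (2015), 917--932.

\bibitem{May}
J.~P. May,
\emph{Problems in infinite loop space theory},
Conference on homotopy theory (Evanston, 1974), Soc. Mat. Mexicana,
1975, pp.~111--125.

\bibitem{Ravenel}
D.~C. Ravenel,
\emph{Nilpotence and periodicity in stable homotopy theory},
Ann. of Math. Stud., vol. 128, Princeton Univ. Press, 1992.

\bibitem{RW}
D.~C. Ravenel and W.~S. Wilson,
\emph{The Morava $K$-theories of Eilenberg--Mac Lane spaces and the
Conner--Floyd conjecture},
Amer. J. Math. \textbf{102} (1980), 691--748.

\bibitem{Rezk}
C.~Rezk,
\emph{The units of a ring spectrum and a logarithmic cohomology
operation},
J. Amer. Math. Soc. \textbf{19} (2006), 969--1014.

\bibitem{Senger}
A.~Senger,
\emph{The Brown--Peterson spectrum is not $\mathbb{E}_{2(p^{2}+2)}$ at
odd primes},
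arXiv:1710.09822v2.

\bibitem{Wilson}
W.~S. Wilson,
\emph{The $\Omega$-spectrum for Brown--Peterson cohomology, part II},
Amer. J. Math. \textbf{97} (1975), 101--123.

\end{thebibliography}

\end{document}
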